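# Presburger Inductive Invariants of Optimal Size for Every Fixed Vector Addition System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leroux proved that non-reachability in a Vector Addition System (VAS) is always witnessed by a Presburger inductive invariant, and asked how large its formula must be. We answer this question for every fixed VAS. When the two configurations have norm at most $N$, the invariant can be a Boolean combination of congruences and linear inequalities whose moduli and coefficients depend only on the VAS and whose constants are $O(N)$. It has a quantifier-free definition of size polynomial in $N$, and a quantified definition of length $O(\log N)$. The bounds $O(N)$ and $O(\log N)$ are optimal. The proof shows that reachability relations are *contractible*: the dominant part of a reachable pair can be scaled down while the rest is kept exactly.

## 1. Introduction

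Leroux [12] showed that if a configuration $s'$ of a VAS is not reachable from $s$, then some Presburger inductive invariant contains $s$ and avoids $s'$. He left the size of this certificate open. Bizière, Leroux and Sutre have since given a forward-only construction [1] and extended the theorem to branching VASs [2]. When the VAS is part of the input, invariants can be of Ackermannian size (see [3], and [5] for further lower bounds). Small invariants are known for continuous Petri nets [3].

In this paper the VAS is arbitrary but fixed, and $s,s'$ have norm at most $N$. Reachability can still be PSPACE-hard in this setting [6]. Finite reachability sets can have size non-elementary in $N$ [13], so linearizing the reachability set as in [12] does not give small invariants. We know of no published elementary bound. We prove that finitely many linear forms, compared with constants $O(N)$, and one modulus always suffice. It follows that some invariant has a formula whose length is linear in the binary length of $(s,s')$. The proof is not effective in the VAS: it gives no bound on the hidden factors.

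The geometric descriptions of [12, 9] say what becomes reachable when a run is pumped up. We need the opposite operation. We borrow from [12] the completion of a separator by lowering the dimension of its domain, and from Rackoff [15] the induction that ignores a large counter. Small semilinear approximations of large reachability sets appear in [4] for two counters. Our induction also carries, as an auxiliary statement, the linear bound on shortest runs conjectured by Jecker (see [6]).

*Outline of the paper:* Sections 2 and 3 fix notation. Section 4 introduces contractible sets, and Section 5 uses them to steer runs. Section 6 proves that reachability relations are contractible. The invariants are constructed in Section 7.

## 2. Vector Addition Systems

We write $\|x\|$ for the maximum norm. A *form* is a linear map $\mathbb R^n\to\mathbb R$. A subspace $V$ is *rational* if it is spanned by $V_{\mathbb Z}=V\cap\mathbb Z^n$. Extending a basis of $V_{\mathbb Z}$ to a basis of $\mathbb Z^n$ splits every vector into its *$V$-coordinates* and its *transverse coordinates*. The least rational subspace containing $X$ is denoted by $\langle X\rangle$, and the convex cone generated by $X$ by $\operatorname{cone}(X)$. Recall that Presburger sets are the Boolean combinations of linear inequalities and congruences, and also the semilinear sets [7].

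A *VAS* is a finite set $A\subseteq\mathbb Z^n$. Its *configurations* are the vectors of $\mathbb N^n$, and its *steps* are the pairs of configurations $x\to x+a$ with $a\in A$. We write $S\to^*S'$ if steps lead from some element of $S$ to some element of $S'$. Otherwise $(S,S')$ is a *separator*, with *domain* $\mathbb N^n\setminus(S\cup S')$. It is *complete* if its domain is empty. In that case $S$ is an *inductive invariant*, that is, closed under steps.

**Definition 2.1.** Let $c,N\ge1$ be integers. Two configurations $x,y$ lie in the same *$(c,N)$-cell* if:

- $x-y\in c!\,\mathbb Z^n$, and
- for every form $\ell$ with integer coefficients in $[-c,c]$, the values $\ell(x),\ell(y)$ are equal, or both above $cN$, or both below $-cN$.

A *$(c,N)$-set* is a union of such cells. A *$(c,N)$-separator* is a separator made of two $(c,N)$-sets.

Increasing $c$ refines the cells. A configuration of norm at most $N$ is a cell by itself. Every Presburger set of configurations is a $(c,1)$-set for some $c$.

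The proof needs a slightly larger model. A *$(d,k)$-system* $\mathcal V$ is a finite directed graph of *states*, with edges labeled by vectors of $\mathbb Z^d\times\mathbb Z^k$. We let $\Delta\ge1$ bound the norms of the labels. A *run* is a path together with *positions* $y_\tau=(x_\tau,z_\tau)\in\mathbb N^d\times\mathbb Z^k$, where consecutive positions differ by the label of the edge. The $d$ coordinates of $x$ are the *counters*.

A *window* $[a,b]$ is the part of a run between times $a\le b$. Its *effect* is $y_b-y_a$, its *gain* is $z_b-z_a$, and its *vector* is $(x_a,x_b,z_b-z_a)$. A run is *shortest* if no shorter run has the same end states and vector. Windows of a shortest run are shortest.

We use two constructions.

- For a set $I$ of counters, $\mathcal V^I$ is the $(d-|I|,k+|I|)$-system in which the coordinates in $I$ may be negative.
- For a subgroup $\Lambda\subseteq\mathbb Z^k$, the system $\mathcal V/\Lambda$ computes gains modulo $\Lambda$. By storing the torsion part of $\mathbb Z^k/\Lambda$ in the state, we view it as a $(d,k-\operatorname{rank}\Lambda)$-system.

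## 3. Infinite Vectors

We work in an ultrapower of $\mathbb R$ by a non-principal ultrafilter on $\mathbb N$, and use three classical principles [8].

- *Transfer:* first-order statements are preserved.
- *Saturation:* countably many internal conditions have a common solution if every finite subfamily has one.
- *Overspill:* an internal property of all sufficiently small infinite integers holds for some standard positive integer.

A standard object and its extension have the same name. Systems, subspaces, subgroups, forms, cones and constants are standard unless stated otherwise. Integer vectors and runs may be nonstandard.

We write $u=O(v)$ if $\|u\|/v$ is finite, $u\ll v$ or $u=o(v)$ if it is infinitesimal, and $u\asymp v$ if it is finite and not infinitesimal. The *direction* of an infinite vector $x$ is the standard part $\operatorname{st}(x/\|x\|)$.

An integer vector is *divisible* if every standard positive integer divides it. Rational linear maps preserve divisibility. For a rational subspace $V$, we write $x\equiv_V y$ if $x-y$ is divisible and lies in $V$. If $T$ is infinite, every point of $V$ is within $o(T)$ of a divisible vector of $V$: round to $\mu V_{\mathbb Z}$, where $\mu\ll T$ is an infinite factorial.

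Let $L$ be an infinite *scale*. For an integer vector $x=O(L)$, put $\bar x=\operatorname{st}(x/L)$. Given a positive infinitesimal $\varepsilon$, an *$\varepsilon$-contraction* of $x$ is a vector $x'$ such that
$$x'\equiv_{\langle\bar x\rangle}x\qquad\text{and}\qquad x'=\varepsilon x+o(\varepsilon L).$$
Thus every rational form that is $o(L)$ on $x$ keeps its exact value. The phrase *for large $\varepsilon$* means for all infinitesimals $\varepsilon$ above some positive infinitesimal.

**Lemma 3.1.** *Let $x=O(L)$, let $\mu\ll L$ be a positive integer, and let $f$ be an integer linear map. For large $\varepsilon$, the vector $x$ has an $\varepsilon$-contraction in $x+\mu\langle\bar x\rangle_{\mathbb Z}$, and $f$ maps the $\varepsilon$-contractions of $x$ onto those of $f(x)$.*

*Proof.* Let $V=\langle\bar x\rangle$. For large $\varepsilon$, both $x-L\bar x$ and $\mu$ are $o(\varepsilon L)$. Subtract from $x$ a divisible vector of $\mu V_{\mathbb Z}$ within $o(\varepsilon L)$ of $(1-\varepsilon)L\bar x$. This gives a contraction $x'$.

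Images and preimages of rational subspaces are rational, so $f(V)=\langle f(\bar x)\rangle$. Hence $f$ maps contractions to contractions. Let $g$ be a rational right inverse of $f:V\to f(V)$. A contraction $y'$ of $f(x)$ is the image of the contraction $x'+g(y'-f(x'))$. ∎

**Lemma 3.2.** *Assume that an internal set contains all $\varepsilon$-contractions of $x$ for large $\varepsilon$. Then, for some standard $m$, it contains every $x'\in x+m!\langle\bar x\rangle_{\mathbb Z}$ with $\|x'-x/m\|\le L/m^2$.*

*Proof.* For infinite $m$, such an $x'$ is a $1/m$-contraction. Apply overspill. ∎

## 4. Contractible Sets

We introduce the contractible sets and study their intersections and their directions.

A standard set $X\subseteq\mathbb Z^n$ is *contractible* if, for every infinite $x\in X$ and for large $\varepsilon$, it contains all $\varepsilon$-contractions of $x$ at scale $\|x\|$. The same then holds at every scale $L$ with $x=O(L)$, because a vector $x\ll L$ has no contraction other than itself. For a set of pairs we write $X_p=\{y\mid(p,y)\in X\}$.

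**Example.** The set $\{(a,b)\in\mathbb N^2\mid b\le 2^a\}$ is contractible. Its complement in $\mathbb N^2$ is not: contracting $(a,2^a+1)$ keeps $a$ and lowers the second coordinate.

**Lemma 4.1.** *Presburger sets are contractible. Contractible sets are closed under finite unions, intersections and products, and under images and preimages by integer linear maps. If $X$ is contractible, there is a constant $C$ such that every non-empty $X_p$ contains a vector of norm at most $C(1+\|p\|)$.*

*Proof.* A contraction preserves congruences. It also preserves an inequality $\ell(x)\ge c$ with $\ell$ rational. Indeed, if $\ell(\bar x)=0$ the value of $\ell$ is unchanged, and otherwise it stays infinite with the same sign for large $\varepsilon$. So Presburger sets are contractible. Unions and intersections are immediate. Preimages, hence products, follow from Lemma 3.1.

If no constant $C$ works, transfer gives $p$ and an element $y$ of least norm in $X_p$ with $\|y\|\gg1+\|p\|$. Contracting $(p,y)$ keeps $p$ and lowers $\|y\|$, a contradiction.

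Applied to $\{(f(x),x)\mid x\in X\}$, this bound shows that every infinite $y\in f(X)$ has a preimage of norm $O(\|y\|)$ in $X$. By Lemma 3.1, $f(X)$ is contractible. ∎

### 4.1. Intersections

Two vectors $x,y\in\mathbb Z^e$ are *alike above $N$* if $x-y$ is divisible and, for every non-zero rational form $\ell$, the values $\ell(x),\ell(y)$ have the same sign and absolute values $\gg N$.

**Lemma 4.2.** *Let $X,Y$ be contractible. If $x\in X_p$ and $y\in Y_p$ are alike above $1+\|p\|$, then $X_p\cap Y_p\ne\emptyset$.*

*Proof.* We use induction on $e$, the case $e=0$ being trivial. No rational form separates $x$ and $y$, so they have the same direction $\theta$. After a unimodular change of coordinates, vectors are pairs $(u',u'')$ and $\langle\theta\rangle=\{u'=0\}$. In this subspace, choose decreasing rational polyhedral cones $K_m$ that contain $\theta$ in their interiors and whose intersection is its ray. For standard $m$, both $x$ and $y$ satisfy the Presburger condition
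$$u''\in K_m,\qquad u''\equiv x''\pmod{m!},\qquad \|u''\|\ge m(1+\|p\|+\|u'\|).$$
Intersect $X$ and $Y$ with this condition, project away $u''$, and apply the induction hypothesis to $x',y'$. Saturation over $m$ gives $(u',x^*)\in X_p$ and $(u',y^*)\in Y_p$. The vectors $x^*,y^*$ have direction $\theta$, a divisible difference, and norms $\gg1+\|p\|+\|u'\|$.

By symmetry assume $T=\|y^*\|\le\|x^*\|$. Choose an infinitesimal $\delta\ge\|x^*/\|x^*\|-\theta\|$ and an infinite factorial $\mu\ll\delta T$. Take $v$ of least norm subject to
$$v\equiv x^*\pmod\mu,\qquad (u',v)\in X_p,\qquad \|v\|\ge T,\qquad \|v/\|v\|-\theta\|\le\delta.$$
Suppose $\|v\|\gg T$. For large $\varepsilon$, the vector congruent to $v$ modulo $\mu$ that is nearest to $\varepsilon\|v\|\theta$ gives a contraction of $(p,u',v)$. It satisfies the same four conditions, against minimality.

Hence $v\asymp T$. Then $(p,u',v)$ and $(p,u',y^*)$ have common contractions with arbitrarily large infinitesimal ratios. One of them lies in $X\cap Y$. ∎

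### 4.2. Directions

Let $Y$ be contractible, let $N$ be infinite, and let $(p,y)\in Y$ with $p=O(N)$. This point *offers* a standard non-zero vector $w$ *above $N$* if $Y_p$ contains a vector $y'$ of direction $w/\|w\|$ such that $\|y'\|\gg N$ and $y'-y$ is divisible. These requirements are a countable conjunction of internal conditions.

**Lemma 4.3.** *There is $y^\circ\in Y_p$ with $y^\circ=O(N)$ such that $y-y^\circ$ is divisible and lies in the cone generated by finitely many integer vectors offered by $(p,y)$ above $N$.*

*Proof.* Fix an infinite factorial $\mu\le N$ and put $V_0=\{0\}$. Let $y_j$ have least norm in $Y_p\cap(y+\mu (V_j)_{\mathbb Z})$. If $\|y_j\|\gg N$, let $\theta_j$ be its direction and put $V_{j+1}=V_j+\langle\theta_j\rangle$. Lemma 3.1 gives $y_{j+1}\ll\|y_j\|$, so $V_{j+1}\neq V_j$. The construction therefore stops at some $y^\circ=O(N)$.

The vector $y_j-y_{j+1}-\|y_j\|\theta_j$ is $o(\|y_j\|)$ and lies in $\sum_{i\le j}\langle\theta_i\rangle$. Split it into summands of norm $o(\|y_j\|)$ in these subspaces. Adding over $j$, we obtain $y-y^\circ=\sum_j k_j$, where $k_j\in\langle\theta_j\rangle$ has direction $\theta_j$.

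By Lemma 3.2 applied to $(p,y_j)$, every vector of $\langle\theta_j\rangle$ close enough to $\theta_j$ is offered. So $\theta_j$ is interior, in $\langle\theta_j\rangle$, to a cone generated by finitely many offered integer vectors. This cone contains $k_j$. ∎

Now consider pairs $(\Omega,N)$, where $N$ is infinite and $\Omega$ is an internal set of points $(p,y)\in Y$ with $p=O(N)$. Such a pair offers $w$ if one of its points offers $w$ above $N$. We *refine* it by decreasing $\Omega$ and increasing $N$.

**Lemma 4.4.** *Consider a non-empty family of such pairs in which any two members have a common refinement. There are integer vectors $w_1,\dots,w_r$, each offered by every member, and a member $(\Omega,N)$ such that $y$ is within $O(N)$ of $\operatorname{cone}(w_1,\dots,w_r)$ for all $(p,y)\in\Omega$.*

*Proof.* There are countably many standard integer vectors. So we can choose successive refinements $(\Omega_j,N_j)$ in the family such that an integer vector offered by all of them is offered by every member. Enumerate these vectors, and let $K_j$ be the cone generated by the first $j$ of them.

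If the lemma fails, each $\Omega_j$ has a point with $\operatorname{dist}(y,K_j)>jN_j$. Saturation gives a point of all the $\Omega_j$ and a number $N$ above all the $N_j$, with $\operatorname{dist}(y,K_j)>jN$ for all $j$. Every integer vector offered by this point above $N$ lies in some $K_j$. This contradicts Lemma 4.3. ∎

## 5. Substitutes

In this section we steer a run along directions that its windows offer repeatedly.

**Definition 5.1.** A system is *tame* if:

- **(L)** for some constant $C$, every shortest run with vector $v$ has length at most $C(1+\|v\|)$, and
- **(K)** for all states $q,q'$, the vectors of the runs from $q$ to $q'$ form a contractible set.

Let $\mathcal V$ be a $(d,k)$-system and let $W\subseteq\mathbb R^{d+k}$ be a rational subspace. Let $I$ be the set of counters that do not vanish identically on $W$, and assume that $\mathcal V^I$ is tame. A *track* is a run of $\mathcal V^I$ with an internal set of marked times and an infinite number $N_0$, such that $\operatorname{dist}(y_\tau,W)\le N_0$ at marked times. Windows of a track begin and end at marked times.

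Encode a run of $\mathcal V^I$ by a pair $(p,y)$. The vector $p$ lists its end states, the initial values of the counters outside $I$, and the transverse coordinates of its effect. The vector $y$ lists the $W$-coordinates of its effect. By Lemma 4.1 these pairs form a contractible set $Y$. Windows of the track have $p=O(N_0)$, so it makes sense to say that they offer vectors of $W$.

A *substitute* for a window is a run of $\mathcal V^I$ with the same $p$. By (L), each $y'\in Y_p$ is realized by a substitute of length $O(N_0+\|y'\|)$.

**Lemma 5.2.** *Let $N\gg N_0$, and let $m\ge1$ and $\delta>0$ be standard. Assume that every finite sequence of vectors from $\{w_1,\dots,w_r\}$ is offered above $N$ by successive windows inside $[a,b]$. Let $u\in y_a+mW_{\mathbb Z}$ with $u=O(N)$, and let $v\in\operatorname{cone}(w_1,\dots,w_r)$ be standard. Assume that $\operatorname{st}(u/N)$ and $\operatorname{st}(u/N)+v$ are positive on $I$.*

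*Then $\mathcal V$ has a run of length $O(N)$, with the end states of $[a,b]$, from $u$ to a position of $y_b+mW_{\mathbb Z}$ within $\delta N$ of $u+Nv$.*

*Proof.* All substitutes below keep the effect modulo $mW_{\mathbb Z}$. Rescale the $w_l$ to unit vectors and write $v=\sum_l\alpha_lw_l$ with $\alpha_l\ge0$. Fix a standard $\eta>0$. Surround each $w_l$ by a rational polyhedral cone of $W$ whose unit vectors are within $\eta$ of $w_l$.

Apply Lemma 4.1 with an integer $T$ as an additional parameter. It gives a constant $C$ such that, whenever $N_0\ll T\le N$, each window offering $w_l$ above $N$ has a substitute with $y'$ in this cone and $T\le\|y'\|\le CT$.

Take a standard integer $j$ and $T=\lfloor N/j^2\rfloor$, and perform $j$ rounds. In each round, for $l=1,\dots,r$, use such substitutes for successive windows offering $w_l$ until their norms add up to at least $\alpha_lN/j$. This needs a standard number of windows. By Lemma 4.3, the gaps around them have substitutes of length $O(N_0)$.

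After $i$ rounds, the position is within $(\eta\sum_l\alpha_l+C'/j)N$ of $u+(i/j)Nv$, and each round has length at most $C'N/j$. Here $C'$ does not depend on $j$. Choose $\eta$ small and then $j$ large. The counters in $I$ stay positive, and the run ends as required. ∎

## 6. The Contractibility of Reachability Relations

We prove in this section that every $(d,k)$-system is tame, by lexicographic induction on $(d,k)$. If $d=0$, the pairs (gain, length) of the paths between two states form a Presburger set by Parikh's theorem [14], and Lemma 4.1 applies. So let $d\ge1$, and assume that all systems with a smaller pair $(d,k)$ are tame.

Consider a run whose length and vector are $O(L)$, translated so that $z_0=0$. It *shrinks* at scale $L$ if, for large $\varepsilon$, every $\varepsilon$-contraction of its vector is the vector of a run of length $o(L)$ with the same end states. By Lemma 3.1, the concatenation of two runs that shrink also shrinks. We will show that all shortest runs shrink.

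The *trace* of the run is the Lipschitz function $\Gamma$ given by
$$\Gamma(\operatorname{st}(\tau/L))=\operatorname{st}(y_\tau/L).$$
Its counter part is denoted by $\gamma$. A real time $t$ stands for a fixed integer time $\tau$ with $\operatorname{st}(\tau/L)=t$. The run is *low* if its length is $\asymp L$ and $\gamma$ is identically zero.

Free a counter $i$ and add a coordinate that counts steps. The resulting system is tame, which gives the following fact.

> (†) For large $\varepsilon$, every $\varepsilon$-contraction of the pair (vector, length) of a window is realized by a run of $\mathcal V^{\{i\}}$ with the same end states.

### 6.1. Runs with large counters

**Lemma 6.1.** *If $\gamma$ vanishes nowhere, the run shrinks.*

*Proof.* Cut the run into a standard number of windows, each so short that some $\gamma_i$ at its start exceeds $\Delta$ times its real duration. The run given by (†) is then too short to exhaust counter $i$, so it is a run of $\mathcal V$. ∎

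**Lemma 6.2.** *If $\gamma(0)=0$, there is a standard $\eta>0$ such that every prefix ending at a time $t_1\le\eta$ with $\gamma(t_1)\neq0$ shrinks.*

*Proof.* We may assume that $\gamma$ is non-zero at arbitrarily small times. Choose $\eta$ so that $W=\langle\Gamma([0,\eta])\rangle$ has least dimension. The set $I$ associated with $W$ is non-empty, and each $\gamma_i$ with $i\in I$ is positive at arbitrarily small times. Up to time $\eta$, the run is a track with all times marked and $N_0\ll L$.

Apply Lemma 4.4 to the pairs (windows inside $[a,b]$, $N$), where $a\ll L$, $b\asymp L$ and $N_0\le N\ll L$. We obtain vectors $w_1,\dots,w_r$ and, after decreasing $\eta$,
$$\Gamma([0,\eta])\subseteq K=\operatorname{cone}(w_1,\dots,w_r).$$
By saturation, for all such $a$ and $N$, each $w_l$ is offered above $N$ by a window that starts after $a$ and ends at a time $o(L)$. Repeating this, we get the first hypothesis of Lemma 5.2 for all such $a,b,N$.

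Fix $t_1\le\eta$ and a counter $i$ with $\gamma_i(t_1)>0$. Contractions leave $x_0$ unchanged. So we must go from $y_0$ to an arbitrary $\varepsilon$-contraction $y'$ of $y_{t_1}$. We build this run in three parts, starting with the last.

*Last part.* Choose times $0<\sigma_1<\dots<\sigma_J=t_1$ such that $\Gamma^*=\frac1J\sum_l\Gamma(\sigma_l)$ is positive on $I$. Refine them to a finite subdivision of $[\sigma_1,t_1]$ with mesh less than $\gamma_i(t_1)/(J\Delta)$. Let $Z$ be the tuple of the integer times of this subdivision and of the positions at these times.

By Lemma 3.1, $y'$ is a component of an $\varepsilon$-contraction $Z^1$ of $Z$. Let $Z^0$ be an $\varepsilon^2$-contraction of $Z$, and put $G=Z^1-Z^0$. Since $G$ is divisible, $Z^0+\frac jJG$ is a $\frac{j\varepsilon}J$-contraction for $1\le j\le J$. Denote the position components of $Z^0$ and $G$ by $y^0_t$ and $g_t$. Each $g_t$ is non-negative on the counters: it is exactly zero on those where $\gamma(t)$ is zero, and positive on the others.

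For $j<J$ and a subdivision time $t\in[\sigma_j,\sigma_{j+1}]$, put
$$u_t=\Big(y^0_t+\frac jJ\,g_t\Big)+\frac1J\sum_{l>j}g_{\sigma_l}.$$
The two definitions at a common endpoint agree. By (†), the bracketed positions at consecutive times are joined by runs of $\mathcal V^{\{i\}}$. The added sum is non-negative on the counters, and at least $\varepsilon L(\gamma_i(t_1)/J-o(1))$ on counter $i$. By the choice of the mesh, the translated runs are runs of $\mathcal V$. Together they lead to $y'$ from
$$u^*=y^0_{\sigma_1}+\frac1J\sum_lg_{\sigma_l}.$$
This position satisfies $u^*\equiv_Wy_{\sigma_1}$ and $u^*=\varepsilon L\Gamma^*+o(\varepsilon L)$.

*Middle part.* By continuity at $0$, the least rational subspace containing the increments of $\Gamma$ on $(0,\sigma_1]$ is $W$. Hence some interval $[\sigma_0,\sigma_1]$ with $\sigma_0>0$ splits into finitely many windows whose effects $e_l$ satisfy $\sum_l\langle\bar e_l\rangle=W$. For a standard $\alpha\in(0,1/J)$, put
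$$\Gamma^\circ=\Gamma^*-\alpha\big(\Gamma(\sigma_1)-\Gamma(\sigma_0)\big).$$
This vector lies in $K$ and is positive on $I$.

Let $u\equiv_Wy_{\sigma_0}$ with $u=\varepsilon L\Gamma^\circ+o(\varepsilon L)$. Take $\alpha\varepsilon$-contractions $e'_l$ of the $e_l$. The error $u^*-u-\sum_le'_l$ is divisible, lies in $W$, and is $o(\varepsilon L)$. Distributing it among the subspaces $\langle\bar e_l\rangle$, we may assume that it is zero. Since $\mathcal V^I$ is tame, the $e'_l$ are effects of substitutes of total length at most $C\alpha\varepsilon L$, with $C$ independent of $\alpha$. We fix $\alpha$ so small that they form a run of $\mathcal V$ from $u$ to $u^*$.

Let $\varepsilon_0$ be an infinitesimal above which these two parts work. We have proved the following internal statement for all infinite $m$.

> Let $\varepsilon_0\le\varepsilon\le1/m$. Let $u\in y_{\sigma_0}+m!W_{\mathbb Z}$ be within $\varepsilon L/m$ of $\varepsilon L\Gamma^\circ$. Let $y'\in y_{t_1}+m!\langle\Gamma(t_1)\rangle_{\mathbb Z}$ be within $\varepsilon L/m$ of $\varepsilon y_{t_1}$. Then a run of length at most $\sqrt\varepsilon L$, with the end states of $[\sigma_0,t_1]$, leads from $u$ to $y'$.

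By overspill it holds for a standard $m$, which we fix. It remains to reach one such $u$.

*First part.* Take $\varepsilon$ large, so that $N=\varepsilon L\gg N_0$. For a small standard $\beta>0$, let $a$ be the first time at which a counter reaches $\beta N$. We have $a\ll L$. Put $W_0=\{z\mid(0,z)\in W\}$. Since $y_a$ is within $N_0$ of $W$, we have $\operatorname{dist}(z_a,W_0)\le C\beta N$.

If $W_0=\{0\}$, keep the prefix up to $a$. Otherwise shorten it by applying (L) to the tame system $\mathcal V/m!(W_0)_{\mathbb Z}$. In both cases, $o(L)$ steps lead to the state of time $a$ with a position $u_0\in y_a+m!W_{\mathbb Z}$. Its counters are $x_a$, and $\|u_0\|\le C'\beta N$ with $C'$ independent of $\beta$.

Let $I'\subseteq I$ be the non-empty set of counters that are $\asymp N$ in $u_0$. The other counters are $o(N)$ and have their original values. Suppose that $I'\ne I$. For a standard $\beta'>0$, let $b\ll L$ be the first time after $a$ at which a counter outside $I'$ reaches $\beta'N$ in the original run. Consider the runs of $\mathcal V^{I'}$ that share with $[a,b]$:

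- the end states,
- the initial and final values of the counters outside $I'$, and
- the effect modulo $m!W_{\mathbb Z}$.

These counter values and the transverse coordinates of the effect have norm at most $\beta'N+o(N)$. By Lemma 4.1 and (L), one of these runs has length at most $C''\beta'N$, with $C''$ independent of $\beta'$. For small $\beta'$ it is a run of $\mathcal V$ from $u_0$. It brings us back to the same situation, at time $b$ and with a larger $I'$.

After at most $d$ repetitions, all counters of $I$ are $\asymp N$. Choosing the successive constants small, we also have $\|u_0\|\le N/(2m)$. Now apply Lemma 5.2 up to time $\sigma_0$, with $v=\Gamma^\circ$, modulus $m!$ and $\delta=1/(2m)$. It leads to a suitable $u$. ∎

**Lemma 6.3.** *A run shrinks if all its low windows shrink.*

*Proof.* If the length is $o(L)$, either Lemma 6.1 applies, or the vector is $o(L)$ and the run itself suffices. Otherwise, apply Lemmas 6.1 and 6.2 to suffixes, and to prefixes read backwards in the reversed system. Every real time $t$ then has a neighborhood with the following property: for each $t'$ in it with $\gamma(t')\ne0$, the window between $t$ and $t'$ shrinks.

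Call $t$ *good* if the prefix up to $t$ shrinks. Let $t^*$ be the supremum of the times up to which every $t$ with $\gamma(t)\ne0$ is good. Let $t^\circ$ be the supremum of $\{0\}\cup\{t<t^*\mid\gamma(t)\ne0\}$. The neighborhood of $t^\circ$ shows that $t^\circ$ is good. The window $[t^\circ,t^*]$ is empty or low, so $t^*$ is good. The neighborhood of $t^*$ now forces $t^*$ to be the final time. ∎

### 6.2. Low runs

We fix a low shortest run, and take its length as the scale $L$. Let $\zeta$ be its gain. The *height* at time $\tau$ is $h_\tau=1+\|x_\tau\|$, and the *weight* of a window $[a,b]$ is $\operatorname{wt}=h_a+h_b$. The gain of a window is written $z$. A *family* is an internal set of windows with disjoint interiors.

Choose $\lambda$ with $\max_\tau h_\tau\ll\lambda\ll L$, and cut the run into $\nu\asymp L/\lambda$ *blocks* of length between $\lambda$ and $2\lambda$. Their total weight is $o(L)$. Splitting a family at the ends of the blocks therefore adds only $o(L)$ to its weight.

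A form $\ell$ on $\mathbb R^k$ is *quiet* if there is a constant $C$ such that every family satisfies
$$\sum|\ell(z)|\le C\sum\operatorname{wt}+o(L).$$
Quiet forms are closed under linear combinations. Let $U$ be the common kernel of the rational quiet forms, and let $\varphi$ be an integer linear map with kernel $U$. The components of $\varphi$ are quiet, and $\bar\zeta\in U$.

A *variant* of a window is a run that is at most twice as long, has the same end states and end counters, and has its gain in $z+U$.

In the next lemma we are given:

- a rational subspace $U'\subseteq U$ that is zero or proper,
- a subgroup $\Lambda$ of finite index in $U'_{\mathbb Z}$, and
- a form $\ell$ that is either $0$, or a quiet form whose rational zeros in $U$ are exactly the rational vectors of $U'$.

Let $w\in U_{\mathbb Z}\setminus U'$ and let $r\ge1$ be an integer. A window is *$(w,r)$-elastic* if there is $g\in\mathbb Z^k$ with $2|\ell(g-z)|\le r|\ell(w)|$ such that, for every integer $|t|\le r$, some variant has its gain in $g+tw+\Lambda$. For standard $w$ this forces $r=O(\text{length})$.

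**Lemma 6.4.** *There are a standard $w\in U_{\mathbb Z}\setminus U'$ and a family of windows, each inside a block, such that the $j$th is $(w,r_j)$-elastic and $\sum_jr_j\asymp L$.*

*Proof.* Put $f(z)=\|\varphi(z)\|+|\ell(z)|$. Fix $C_1\ge1$ such that $\sum f(z)\le C_1\sum\operatorname{wt}+o(L)$ for all families.

Call a window *pliable* at an infinite scale $R$ if $\ell(z)\ll R$ and there is an integer vector $z^*=O(R)$ such that:

- $\ell(z^*)\ll R$ and $\operatorname{st}(z^*/R)\in U\setminus U'$, and
- for large $\varepsilon$, every $\varepsilon$-contraction of $z^*$ at scale $R$ is congruent modulo $\Lambda$ to the gain of a variant.

A pliable window is $(w,r)$-elastic for a standard $w$ and some $r\asymp R$. To see this, let $V=\langle\operatorname{st}(z^*/R)\rangle$ and take $m$ from Lemma 3.2. Choose $w\in m!V_{\mathbb Z}\setminus U'$, choose $g\in z^*+m!V_{\mathbb Z}$ within $o(R)$ of $z^*/m$, and put $r=\lfloor R/(2m^2\|w\|)\rfloor$. We have $\ell(g-z)\ll R$, and $\ell(w)\ne0$ unless $\ell=0$.

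It suffices to find the required family with finitely many vectors $w$, since one of them then carries a sum $\asymp L$.

*Case 1: $U'\ne\{0\}$.* For a window put $R=\operatorname{dist}(z,U')$. Suppose that $\operatorname{wt}+f(z)\ll R$, and choose $z^*\in z+\Lambda$ with $z^*=O(R)$. Since $\mathcal V/\Lambda$ is tame, for large $\varepsilon$ the contractions of $z^*$ are realized modulo $\Lambda$ by runs of length $o(R)$ with the same ends. So the window is pliable. By saturation there is a standard $\delta>0$ such that every window with $\operatorname{wt}+f(z)\le\delta R$ is $(w,r)$-elastic for some $\|w\|\le1/\delta$ and $r\ge\delta R$.

Some rational form vanishes on $U'$ but not on $U$, so it is not quiet. Hence, for any constant $C$, some family has $\sum R-C\sum\operatorname{wt}$ positive and $\asymp L$. We may split this family at the ends of the blocks. Its windows with $\operatorname{wt}+f(z)>\delta R$ contribute at most $\frac{1+C_1}\delta\sum\operatorname{wt}+o(L)$ to $\sum R$. With $C=(1+C_1)/\delta$, the remaining windows have $\sum R\asymp L$.

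*Case 2: $U'=\{0\}$.* We first find a standard $\delta_1>0$ with the following property:

> (‡) A window $[a,b]$ with equal end states and with $\|x_b-x_a\|,\|z\|\le\delta_1h_a$ has length at most $h_a$.

By overspill it is enough to check this for infinitesimal $\delta_1$. If $h_a$ is finite, the window has effect zero, so it is empty. Otherwise let $I$ be the set of counters that are $\asymp h_a$ at time $a$. Property (L) for $\mathcal V^I$ gives a run of length $o(h_a)$ with the same ends, and this is a run of $\mathcal V$. As the window is shortest, (‡) follows.

A *$\delta$-loop* is a window $[a,b]$ with equal end states and $\|x_b-x_a\|+f(z)\le\delta h_a$. It is *active* if $\|z\|>\delta_1h_a$.

We claim that an active $\delta$-loop is pliable at scale $h=h_a$ when $\delta$ is infinitesimal and $h$ is infinite. Define $I$ as above, and choose an infinite $R_0$ with $\delta h\le R_0\ll h$. Consider the runs of $\mathcal V^I$ from $x_a$ to $x_b$ with the same end states whose gain $z'\in\mathbb Z^k$ satisfies
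$$z'\in z+U,\qquad|\ell(z')|\le R_0,\qquad\|z'\|\ge\delta_1h.$$
Let $z^*$ be such a gain of least norm. Suppose that $\|z^*\|\gg h$, and let $\theta\in U$ be its direction. If $\ell\ne0$, then $\ell$ is non-zero on some integer vector of $\langle\theta\rangle$. Adding a divisible multiple of that vector, of size $o(\varepsilon\|z^*\|)$, we obtain an $\varepsilon$-contraction of $z^*$ on which $|\ell|\le R_0$. If $\ell=0$, any contraction will do. For large $\varepsilon$, property (K) contradicts the minimality of $z^*$. So $z^*\asymp h$. For large $\varepsilon$, its contractions are realized in $\mathcal V^I$ by runs of length $o(h)$, which are runs of $\mathcal V$. This proves the claim.

By saturation there is a standard $\delta\in(0,\delta_1]$ such that every active $\delta$-loop with $h_a\ge1/\delta$ is $(w,r)$-elastic for some $\|w\|\le1/\delta$ and $r\ge\delta h_a$. We distinguish two subcases.

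*Case 2a: some family of active $\delta$-loops inside blocks has weight $\asymp L$.* If those with $h_a\ge1/\delta$ have weight $\asymp L$, we are done. Otherwise the family contains $\asymp L$ loops with $h_a<1/\delta$. For them $x_a=x_b$ and $z\in U\setminus\{0\}$. Taking zero, one or two copies shows that they are $(z,1)$-elastic. At least half of them have length below a standard bound, so these have finitely many gains.

*Case 2b: every such family has weight $o(L)$.* Call a window *bad* if it is an active $\delta$-loop or satisfies $f(z)>2C_1\operatorname{wt}$. By the choice of $C_1$, every family of bad windows inside blocks has weight $o(L)$.

Scan each block from left to right. As soon as the current piece contains a bad window, discard its last step and start a new piece. The bad windows found in this way form a family. Hence the pieces have total weight $o(L)$ and total length $L-o(L)$. They contain no bad window.

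In one piece, consider the times with $2^i\le h_\tau<2^{i+1}$. The triples $(x_\tau,\varphi(z_\tau),\ell(z_\tau))$ at these times have diameter $O(2^i)$. So these times fall into a standard number of classes, independent of $i$, such that any two times of one class bound a $\delta$-loop. This loop is not active, so by (‡) each class has $O(2^i)$ elements. Summing over $i$, the length of every window of the piece is at most a constant times its maximal height.

Choose an infinitesimal $\eta$ such that the total weight of the pieces is $o(\eta L)$. Retain the pieces whose length $R$ satisfies $\operatorname{wt}\le\eta R$. Their total length is $L-o(L)$, and each has $f(z)\ll R$. At its own scale $R$, a retained piece has no low window, so it shrinks by Lemma 6.3. If $z\ll R$, its vector would be its own contraction, and the piece would not be shortest. Hence $z\asymp R$, and the piece is pliable with $z^*=z$. By saturation, finitely many vectors $w$ and one standard positive lower bound on $r/R$ serve for all retained pieces. ∎

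Taking $U'=\{0\}$ and $\ell=0$ shows that $U\ne\{0\}$. So $\mathcal V/U_{\mathbb Z}$ is tame. By (L), every window has a *short variant*, of length $O(\operatorname{wt}+\|\varphi(z)\|)$. Over any family, the short variants have total length $O(\sum\operatorname{wt})+o(L)$.

A *choice* is an internal selection of one variant for each block. Its *value* is $\operatorname{st}(\zeta'/L)$, where $\zeta'$ is its total gain. The set $F$ of values satisfies $\bar\zeta\in F\subseteq U$.

**Lemma 6.5.** *The vector $\bar\zeta$ is interior to $\operatorname{cone}(F)$ in $U$.*

*Proof.* Otherwise some form $\ell$, non-zero on $U$, satisfies $\ell\le0$ on $F$ and $\ell(\bar\zeta)=0$.

Take a family, and split its windows and its gaps at the ends of the blocks. Keeping the windows and replacing the gaps by short variants is a choice. Therefore $\sum\ell(z)\le C\sum\operatorname{wt}+o(L)$, with $C$ independent of the family. The same inequality for the family of gaps, together with $\ell(\zeta)\ll L$, gives the opposite bound. Applying these bounds separately to the windows with $\ell(z)\ge0$ and to the others shows that $\ell$ is quiet.

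Let $U'$ be spanned by the rational zeros of $\ell$ in $U$, and apply Lemma 6.4. In the $j$th window, one of the variants with $t=\pm r_j$ increases $\ell$ by at least $r_j|\ell(w)|/2$. Using these variants and keeping the rest of the run gives a value on which $\ell>0$, a contradiction. ∎

**Lemma 6.6.** *Low shortest runs shrink.*

*Proof.* Apply Lemma 6.4 repeatedly with $\ell=0$. We obtain a basis $w_1,\dots,w_e$ of $U$, where $w_i$ comes from the subgroup $\Lambda_{i-1}=\mathbb Zw_1+\dots+\mathbb Zw_{i-1}$ and its span. The $r_j$ of one block add up to $O(\lambda)$. So there is an integer $r\asymp\lambda$ such that, for each $i$, there are $\asymp\nu$ blocks having variants with gains in $g+tw_i+\Lambda_{i-1}$ for all $|t|\le r$. Here $g$ depends on $i$ and on the block.

Take $\varepsilon$ so large that $\lambda$ and the total length of the short variants of the blocks are $o(\varepsilon L)$. Contractions leave the end counters unchanged. So we must realize an $\varepsilon$-contraction $\zeta'$ of $\zeta$.

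*Approximating $\zeta'$.* By Lemma 6.5, $\bar\zeta$ is interior to the cone generated by the values $f_1,\dots,f_s$ of finitely many choices. Let $\alpha>0$ be standard. For each $i$, reserve $\lfloor\alpha\varepsilon\nu\rfloor$ of the blocks found for $w_i$, using disjoint sets, and select their variants with $t=0$. Their total gain is $\varepsilon Lv$ with $\|v\|\le C\alpha$. For small $\alpha$ we can write
$$\bar\zeta-\operatorname{st}(v)=\sum_l\alpha_lf_l,\qquad\alpha_l\ge0.$$

In every other block, give the coefficient $\alpha_l\varepsilon$ to its variant in the $l$th choice, and the coefficient $1-\varepsilon\sum_l\alpha_l$ to its short variant. Together with the reserved blocks, this fractional selection has gain $\zeta'+o(\varepsilon L)$ and length $O(\varepsilon L)$.

We round it by the Shapley–Folkman argument. The fractional selections on the unreserved blocks that have the same total gain and length form a polytope. At a vertex, at most $k+1$ blocks are fractional. Rounding these gives a choice with the same two estimates.

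*Correcting the error.* Consider the differences between the selected gains and the original ones in the finite group $U_{\mathbb Z}/\Lambda_e$. By repeatedly deleting zero-sum subsequences, we find a standard number of blocks whose differences have the same sum as all of them. Restore these blocks to their original form. The error between $\zeta'$ and the total gain is still $o(\varepsilon L)$, and it now lies in $\Lambda_e$.

For $i=e,\dots,1$, cancel the $w_i$-coordinate of the error by changing $t$ in $o(\varepsilon\nu)$ of the unrestored blocks reserved for $w_i$. The error remains $o(\varepsilon L)$ and moves into $\Lambda_{i-1}$. At the end it is zero, and the length is $O(\varepsilon L)$. ∎

By Lemmas 6.3 and 6.6, every shortest run shrinks at every scale at which its length and vector are $O(L)$. If (L) failed, some shortest run with vector $v$ would have length $L\gg1+\|v\|$. At this scale $v$ is its own contraction for large $\varepsilon$, so a shorter run would exist. Thus (L) holds. Property (K) follows by taking a shortest run with vector $v$ and the scale $L=\|v\|$. This completes the induction.

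**Theorem 6.7.** *Every $(d,k)$-system is tame. In particular, the reachability relation of every VAS is contractible.*

## 7. Complete Separators with Linear Constants

In this section we complete a separator by removing one subspace at a time from its domain.

Fix a VAS, viewed as an $(n,0)$-system $\mathcal V$. Fix also a rational subspace $V\subseteq\mathbb R^n$, an integer linear map $\varphi$ with kernel $V$, and an integer $c_0\geq1$. Let $c\ge c_0$ bound the absolute values of the coefficients of $\varphi$. We define $E_{c,N}$ as the set of configurations $x$ such that:

- $\|\varphi(x)\|\le c_0N$, and
- $|\ell(x)|>cN$ for every form $\ell$ with integer coefficients in $[-c,c]$ that does not vanish on $V$.

This is a $(c,N)$-set. A *jump* replaces a configuration of $E_{c,N}$ by any configuration of the same $(c,N)$-cell.

**Proposition 7.1.** *There is $c$ such that the following holds for all $N$. If steps and jumps lead from $s$ to $s'$, then the $(c_0,N)$-cells $P,P'$ of $s,s'$ satisfy $P\to^*P'$.*

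*Proof.* Otherwise transfer gives a counterexample with $c$ infinite. It contains a non-trivial jump, so $V\ne\{0\}$. Put $N_0=\lceil\sqrt c\rceil N$. Call a set *simple* if it is defined by a standard Presburger formula with parameters $O(N_0)$. The cells $P,P'$ are simple.

For $x\in E_{c,N}$, let $[x]$ be the set of configurations that have the transverse coordinates of $x$ and whose $V$-coordinates are alike those of $x$ above $N_0$. It contains the $(c,N)$-cell of $x$. It is the intersection of a decreasing sequence of simple sets, each involving one modulus and finitely many forms. We call these its *approximations*.

Theorem 6.7 and Lemma 4.2 give, for simple sets $Q,Q'$,
$$Q\to^*[x]\ \text{ and }\ [x]\to^*Q'\quad\Longrightarrow\quad Q\to^*Q'.\tag{1}$$
Here the parameter $p$ of Lemma 4.2 consists of the parameters of $Q,Q'$ and the transverse coordinates of $x$. By saturation, (1) also holds when $Q$ or $Q'$ has the form $[y]$.

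Let $x_0,\dots,x_M$ be the targets of the jumps. Call an interval $[i,j]$ *linked* if $[x_i]\to^*[x_j]$. Intervals with $j-i\le1$ are linked, and by (1) so is the union of two linked intervals $[i,j]$ and $[j,l]$. Again by (1), $[0,M]$ is not linked, since we have a counterexample. The difficulty is that $M$ may be infinite.

Let $I$ be the set of counters that do not vanish on $V$. Jumps change only these counters. Deleting the jumps thus gives a track in $\mathcal V^I$, for $W=V$, with marked positions $y_i\equiv_Vx_i$.

Enumerate the standard non-zero integer vectors of $V$, and build a decreasing sequence of unlinked intervals, starting from $[0,M]$. At stage $j$, pass if possible to an unlinked subinterval in which no window offers the $j$th vector above $N_0$. Apply Lemma 4.4 to this sequence, and take a sufficiently late term. We obtain vectors $w_1,\dots,w_r$ and an unlinked interval $[a,b]$ such that:

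- **(a)** the effect of every window inside $[a,b]$ is within $O(N_0)$ of $K=\operatorname{cone}(w_1,\dots,w_r)$, and
- **(b)** every unlinked subinterval of $[a,b]$ contains, for each $l$, a window offering $w_l$ above $N_0$.

We claim that every finite sequence of the $w_l$ is offered by successive windows inside $[a,b]$. By saturation it suffices to meet finitely many of the internal conditions in the definition of offering. Let $a'$ be least such that $[a,a']$ contains a window meeting these conditions for the first vector. If $a'>a$, then $[a,a'-1]$ is linked by (b). So $[a,a']$ is linked, $[a',b]$ is unlinked, and we can continue with the next vector. This proves the claim.

The claim involves countably many substitutes, all with effects of norm $\gg N_0$. By saturation it therefore holds above some $N_1\gg N_0$.

Let $Q,Q'$ be approximations of $[x_a],[x_b]$. Their sign conditions, together with positivity on $I$, define open rational polyhedral cones $O,O'$ of $V$. These contain the $V$-components of $x_a$ and $x_b$ respectively.

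Suppose that $(O+K)\cap O'=\emptyset$. Then $O+K-O'$ is the interior of a rational polyhedral cone and misses $0$. So some rational form $\ell$ in the $V$-coordinates is positive on $O$, non-negative on $K$, and negative on $O'$. There is $i$ with $a\le i<b$ and $\ell(x_i)>0>\ell(x_{i+1})$. The steps following $x_i$ end in $[x_{i+1}]$. Hence $\ell$ is negative on the effect of the window $[i,i+1]$, with absolute value $\gg N_0$. This contradicts (a).

So there are standard $\bar u\in O$ and $v\in K$ with $\bar u+v\in O'$. Choose $u\equiv_Vx_a$ with $u=N_1\bar u+o(N_1)$. Then $u\in Q$. Lemma 5.2, with the modulus of $Q'$ and a small $\delta$, gives a run of the VAS from $u$ into $Q'$. By saturation $[a,b]$ is linked, a contradiction. ∎

We deduce the main theorem. Its case $N=1$ is the theorem of [12] on Presburger separators. The point is that $c$ does not depend on $N$.

**Theorem 7.2.** *For every VAS and every $c_0$ there is $c$ such that, for all $N\ge1$, every $(c_0,N)$-separator is included in a complete $(c,N)$-separator.*

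*Proof.* We maintain an integer $c$ and a finite set $\mathcal W$ of rational subspaces with the following property. For all $N$, every $(c_0,N)$-separator is included in a $(c,N)$-separator $(S,S')$ whose domain lies within distance $cN$ of $\bigcup\mathcal W$. Initially $c=c_0$ and $\mathcal W=\{\mathbb R^n\}$.

Pick $V\in\mathcal W$ and $\varphi$ with kernel $V$. Choose $c_1\ge c$ such that $\|\varphi(x)\|\le c_1N$ whenever $\operatorname{dist}(x,V)\le cN$. Proposition 7.1, applied to $c_1$, gives a constant $c_2$. Let $T$ be the set of configurations of $E=E_{c_2,N}$ that can be reached from $S$ by steps and jumps. It is a $(c_2,N)$-set.

The pair $(S\cup T,\ S'\cup(E\setminus T))$ is a separator. Indeed, a run from $S\cup T$ into $E$ ends in $T$. A run from $S\cup T$ into $S'$ would give $S\to^*S'$ by Proposition 7.1.

Let $x$ be a point of the new domain within $cN$ of $V$. Since $x\notin E$, we have $|\ell(x)|\le c_2N$ for one of finitely many integer forms $\ell$ that do not vanish on $V$. So $x$ is within $O(N)$ of the proper subspace $V\cap\ker\ell$. After increasing $c$, we can replace $V$ in $\mathcal W$ by these subspaces.

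None of these constants or subspaces depends on $N$. Each replacement decreases the multiset of dimensions, so $\mathcal W$ eventually becomes empty. The domain is then empty. ∎

Formulas are words over a finite alphabet, with integers written in binary. From now on, asymptotic notation has its usual meaning, with factors depending on the VAS.

**Corollary 7.3.** *For every VAS of dimension $n$ there is $c$ with the following property. Let $N\ge2$ and $\|s\|\le N$. The least $(c,N)$-set that contains $s$ and is closed under steps avoids every configuration of norm at most $N$ that is not reachable from $s$. This inductive invariant is defined by:*

1. *a quantifier-free formula with $O(N^n)$ atoms, bounded coefficients, one fixed modulus, and constants $O(N)$;*
2. *a Presburger formula of length $O(\log N)$.*

*Proof.* Apply Theorem 7.2 with $c_0=1$ to $\{s\}$ and the set of unreachable configurations of norm at most $N$. This gives the first statement.

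A cell is determined by its residue, by which forms lie above $cN$ or below $-cN$, and by the values of a basis of the remaining forms. So there are $O(N^n)$ cells, each a conjunction of boundedly many atoms. This proves (1).

For (2), let $R_0(x,y)$ say that $x,y$ lie in the same cell, or that a step leads from the cell of $x$ to the cell of $y$. This formula has length $O(\log N)$. Using the doubling trick of Savitch and of Stockmeyer and Meyer, put
$$R_{i+1}(x,y):=\exists z\,\forall u,v\ \big[\big((u,v)=(x,z)\vee(u,v)=(z,y)\big)\Rightarrow R_i(u,v)\big].$$
When variables are reused, each level adds a bounded number of symbols. The invariant is defined by $R_i(s,y)$ as soon as $2^i$ exceeds the number of cells. ∎

**Remark 7.4.** The bounds $O(N)$ and $O(\log N)$ are optimal. For the VAS $\{-1\}$, the only inductive invariant that contains $N-1$ and avoids $N$ is $\{0,\dots,N-1\}$. With bounded coefficients and moduli, a quantifier-free definition of this set needs a constant $\Omega(N)$. These sets are pairwise distinct, so by counting, their formulas have length $\Omega(\log N)$ for infinitely many $N$.

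## 8. Conclusion

We have shown that VAS reachability relations are contractible. As a consequence, for each VAS, one explicit abstraction with thresholds linear in $N$ is exact on all configurations of norm at most $N$. Non-reachability therefore has certificates of length linear in the binary length of the two configurations.

The dependence on the VAS is not settled here. The constant $c$ comes from saturation, and the proof does not compute it. We leave open whether $c$ can be bounded by an Ackermannian function of the VAS. We also leave open whether Theorem 7.2 extends to the branching VASs of [2].
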